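\documentclass[titlepage,11pt]{article}
\usepackage{latexsym}
\usepackage{amsfonts}
\usepackage{amsmath}
\newcommand\bbox{\hfill \quad \rule{4pt}{9pt}\bigbreak}
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\In}{\operatorname{In}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\claim}[2]{\medskip\noindent(#1) {\em #2}\medskip}
\newtheorem{thm}{}[section]

\title{Covering terminal cuts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given $k$ terminals in a digraph, we want a small set of vertices that includes a minimum cut between every two sets of
terminals. Kratsch and Wahlstr\"om found such a set of size $O(k^3)$ with a randomized algorithm. We show that $k^2+k$
vertices suffice, which is best possible up to a constant factor, and that they can be found deterministically in polynomial
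time. One consequence is a deterministic polynomial kernel for the odd cycle transversal problem.
\end{abstract}

\section{Introduction}

Digraphs are finite, without loops or parallel arcs, and their paths are directed. An undirected graph is treated as a
digraph with an arc in each direction for each edge. For $A,B\subseteq V(G)$, an {\em $(A,B)$-separator} in a digraph $G$ is a
set of vertices that meets every path from $A$ to $B$, including paths with one vertex. We write $\kappa(A,B)$ for the minimum
size of such a set. By Menger's theorem, this is also the maximum number of disjoint paths from $A$ to $B$.

Let $S,T\subseteq V(G)$, not necessarily disjoint, and call the members of $S\cup T$ {\em terminals}. A set $Z\subseteq V(G)$
is a {\em cover} for $(S,T)$ if
\begin{itemize}
\item $S\cup T\subseteq Z$
\item for all $A\subseteq S$ and $B\subseteq T$, some minimum $(A,B)$-separator is a subset of $Z$.
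\end{itemize}
A cover also allows for the deletion of terminals. If $D\subseteq S\cap T$ is disjoint from $A\cup B$, then the
$(A\cup D,B\cup D)$-separators in $G$ are the unions of $D$ with the $(A,B)$-separators in $G\setminus D$.

Kratsch and Wahlstr\"om~\cite{KW} proved the ``cut-covering lemma'':

\begin{thm}\label{old}
There is a randomized polynomial-time algorithm that, given a digraph $G$ and $S,T\subseteq V(G)$, finds with high probability
a cover for $(S,T)$ with $O(pqr)$ non-terminal vertices, where $p=|S|$, $q=|T|$ and $r=\kappa(S,T)$.
\end{thm}

This is a basic tool in kernelization and in graph sparsification, and it left two questions. The first is the true size of a
smallest cover. With $k$ terminals, \ref{old} gives $O(k^3)$. He, Li and Wahlstr\"om~\cite{HLW} reduced this to $O(k^2)$ for
acyclic digraphs, and showed that $\Omega(k^2)$ can be necessary, but for general digraphs, and for undirected graphs, the gap
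remained. The second question is whether randomness is needed. We answer both:

\begin{thm}\label{main}
There is a deterministic polynomial-time algorithm that, given a digraph $G$ and $S,T\subseteq V(G)$, finds a cover for $(S,T)$
with at most $r(p+q-r)$ non-terminal vertices, where $p=|S|$, $q=|T|$ and $r=\kappa(S,T)$.
\end{thm}

Since $r(p+q-r)=pq-(p-r)(q-r)$, the bound is at most $pq$. This cannot be improved to less than $pq/4$. For let $S,T$ be
disjoint, and partition them into pairs $S_i$ and $T_j$. For all $i,j$ add a vertex $v_{ij}$, with arcs from both members of
$S_i$ and to both members of $T_j$. The only minimum $(S_i,T_j)$-separator is $\{v_{ij}\}$, so every cover contains all these
vertices. We have not determined the best constant, and we have made no attempt to keep the exponent of the running time small.

Here are two consequences. In the first, graphs may have parallel edges. The bound that follows from \ref{old} is $O(k^3)$, and
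again the order $k^2$ is best possible~\cite{HLW}.

\begin{thm}\label{edges}
Let $G$ be an undirected graph, let $X\subseteq V(G)$, and let $k$ edges have an end in $X$. In deterministic polynomial time
we can contract edges with no end in $X$, to obtain a graph with at most $k^2+k$ edges in which, for every partition
$(X_1,X_2)$ of $X$, the minimum size of an edge-cut between $X_1$ and $X_2$ is the same as in $G$.
\end{thm}

An {\em odd cycle transversal} of an undirected graph is a set of vertices whose deletion leaves a bipartite graph. Kratsch and
Wahlstr\"om~\cite{KWoct} gave a randomized polynomial kernel for the problem of finding a small one, and asked for a
deterministic kernel.

\begin{thm}\label{oct}
There is a deterministic polynomial-time algorithm that, given an undirected graph $G$ and $k\ge 1$, either decides whether $G$
has an odd cycle transversal of size at most $k$, or outputs a graph with $O(k^9)$ vertices that has such a transversal if and
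only if $G$ does.
\end{thm}

The plan of the proof resembles that of the rooted grid theorem of Marx, Seymour and Wollan~\cite{MSW}. They shrink a graph one step at
a time, keeping the hypothesis that no small separation cuts the roots off from the grid. The only obstacle to a step is a
separation of exactly the critical order, and in their setting such separations can be cut away. We shrink the graph in a
similar way, keeping all the numbers $\kappa(A,B)$ at once; the step we use is the one used in~\cite{KW}. Now the critical
separations cross one another and cannot be cut away, so we must show instead that they obstruct only a few vertices.

The new ingredient is this count. We replace every vertex by $N$ copies, and measure the dimension of a space of matrices
associated with the resulting digraph. The dimension is at most $pqN^2$. We then raise $N$ gradually, adding one copy at a time,
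and show that each new copy of an obstructed vertex raises the dimension by about $2N$. So each obstructed vertex accounts for
about $N^2$ dimensions, and there are at most $pq$ of them.

Several of the tools are borrowed. The description of disjoint paths by ranks of matrices goes back to Mason~\cite{Mason} and
Ingleton and Piff~\cite{IP}, and tensor products of the resulting vectors are central to~\cite{KW}. The step in which a copy is
added is in the spirit of Terracini's lemma. The Wronskian argument in \ref{explicit} is adapted from the subspace designs of
Guruswami and Kopparty~\cite{GK}, and the idea of using such designs to make a block matrix detect matchings is, to our
knowledge, due to Chatterjee, Ghosh, Gurjar, Raj and Thierauf~\cite{CGGRT}. We prove the version that we need.

\section{Matrices}

In this section $G$ is a digraph with vertex set $V=\{1,\ldots,n\}$, and $S,T\subseteq V$. Let $N>2n$ be an integer, and let
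$c(v)\in\{N,N+1\}$ for each $v\in V$. The {\em copies} of $v$ are the pairs $(v,i)$ with $1\le i\le c(v)$. For $X\subseteq V$,
let $X_c$ be the set of copies of members of $X$, and let $c(X)=|X_c|$. Put $m=c(V)$.

An ordered pair $(u,w)$ of vertices is {\em permitted} if $u=w$ or $uw$ is an arc, and in that case every pair consisting of a
copy of $u$ and a copy of $w$ is also called permitted. A {\em $c$-matrix} is a rational matrix $K$, with rows and columns
indexed by $V_c$, such that $K_{ab}=0$ unless $(a,b)$ is permitted. For any matrix $M$ indexed by $V_c$, and $X,Y\subseteq V$,
we denote by $M[X,Y]$ the submatrix with rows $X_c$ and columns $Y_c$.

Let $K$ be an invertible $c$-matrix, and let $M=K^{-1}$. For $a,b\in V_c$, let $f_a\in\mathbb{Q}^{S_c}$ be column $a$ of $M$
restricted to $S_c$, and let $g_b\in\mathbb{Q}^{T_c}$ be row $b$ of $M$ restricted to $T_c$. Define
\[
\Theta(K)=\operatorname{span}\{f_a\otimes g_b\;:\;(a,b)\mbox{ is permitted}\},\qquad d(K)=\dim\Theta(K).
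\]
Thus $d(K)\le c(S)c(T)\le m^2$. (The derivative of $M[S,T]$ with respect to $K_{ab}$ is $-f_a\otimes g_b$, so $d(K)$ counts the
directions in which $M[S,T]$ moves when $K$ is perturbed.) We begin with a standard identity.

\begin{thm}\label{nullity}
If $K$ is an invertible $c$-matrix with inverse $M$, then for all $X,Y\subseteq V$,
\[
\rank M[X,Y]=\rank K[V\setminus Y,V\setminus X]+c(X)+c(Y)-c(V).
\]
\end{thm}
\Proof
The map $y\mapsto My$ is a bijection from the set of vectors $y$ that vanish outside $Y_c$ and for which $My$ vanishes on $X_c$,
to the set of vectors $x$ that vanish on $X_c$ and for which $Kx$ vanishes outside $Y_c$. So the kernels of the two submatrices
have the same dimension. They have $c(Y)$ and $c(V)-c(X)$ columns respectively, and \ref{nullity} follows.~\bbox

Every separator constrains $\Theta(K)$, as follows.

\begin{thm}\label{sep}
Let $K$ be an invertible $c$-matrix with inverse $M$, let $A\subseteq S$ and $B\subseteq T$, and let $C$ be an
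$(A,B)$-separator. Then there are subspaces $U\subseteq\mathbb{Q}^{A_c}$ and $U'\subseteq\mathbb{Q}^{B_c}$, each of dimension
at most $c(C)$, such that
\begin{itemize}
\item $U$ contains the columns of $M[A,B]$, and $U'$ contains its rows
\item for every permitted pair $(a,b)$, either the restriction of $f_a$ to $A_c$ belongs to $U$, or the restriction of $g_b$ to
$B_c$ belongs to $U'$.
\end{itemize}
\end{thm}
\Proof
Let $L$ be the set of vertices that can be reached from $A\setminus C$ in $G\setminus C$, and let $R=V\setminus(L\cup C)$. Then
$A\subseteq L\cup C$ and $B\subseteq C\cup R$, and no permitted pair goes from $L$ to $R$. Hence $K[L,R]=0$, and by
\ref{nullity}, $M[L\cup C,C\cup R]$ has rank $c(C)$. Let $U$ be the column space of its submatrix $M[A,C\cup R]$, and let $U'$
be the row space of its submatrix $M[L\cup C,B]$. The first bullet is clear. The second holds because, if $(a,b)$ is permitted,
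then $a\in(C\cup R)_c$ or $b\in(L\cup C)_c$.~\bbox

We also need lower bounds on ranks. Let us call a $c$-matrix {\em rich} if it is invertible and its inverse $M$ satisfies
\[
\rank M[X,Y]\ge N\kappa(X,Y)-3n^2
\]
for all $X,Y\subseteq V$. A generic $c$-matrix is rich. The next two results construct a rich matrix without randomness.

\begin{thm}\label{explicit}
In time polynomial in $m$ we can find an integer $c$-matrix $W$ such that for all $X,Y\subseteq V$,
\[
\rank W[V\setminus Y,V\setminus X]\ge\bigl(n-|X|-|Y|+\kappa(X,Y)\bigr)(N-2n).
\]
\end{thm}
\Proof
If $(u,w)$ is permitted, let the entry of $W$ in row $(u,l)$ and column $(w,i)$ be the $(l-1)$st derivative of $(x+w)^{-i}$ at
$x=u$, multiplied by $((2n)!)^{2N+1}$. These numbers are integers, with polynomially many digits. Let all other entries be zero.

\claim{1}{Let $(u_1,w_1),\ldots,(u_\mu,w_\mu)$ be permitted pairs of vertices, with $u_1,\ldots,u_\mu$ distinct and
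$w_1,\ldots,w_\mu$ distinct. Then $W[\{u_1,\ldots,u_\mu\},\{w_1,\ldots,w_\mu\}]$ has rank at least $\mu(N-2n)$.}

\noindent
We show that the columns $(w_j,i)$ of this submatrix with $i\le N-2n$ are linearly independent. Suppose that they satisfy a
non-trivial linear relation, with coefficients $\lambda_{ji}$, and put
\[
h_j(x)=\sum_{i=1}^{N-2n}\lambda_{ji}(x+w_j)^{-i}.
\]
We may renumber so that the non-zero functions among these are $h_1,\ldots,h_\rho$, where $1\le\rho\le n$. They have different
poles, and so they are linearly independent. Hence their Wronskian $\Omega$, the determinant whose $j$th column is
$(h_j,h_j',\ldots,h_j^{(\rho-1)})$, is a non-zero rational function. Its only possible poles are $-w_1,\ldots,-w_\rho$. Only
the $j$th column has a pole at $-w_j$, so this pole of $\Omega$ has order at most $N-2n+\rho-1$. Also $\Omega$ tends to zero at
infinity. Consequently $\Omega$ has fewer than $\rho(N-2n+\rho-1)$ zeros, counted with multiplicity.

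Now let $1\le j\le\rho$, and let $h$ be the sum of all $h_{j'}$ such that $(u_j,w_{j'})$ is permitted. The linear relation, read
in the rows that are copies of $u_j$, says that $h$ has a zero of order at least $N$ at $u_j$. Since $h_j$ is one of the
summands, replacing $h_j$ by $h$ does not change $\Omega$. After this replacement, every entry of the $j$th column vanishes at
$u_j$ to order at least $N-\rho+1$, and no column has a pole there. So $\Omega$ has at least $\rho(N-\rho+1)$ zeros. Therefore
$N-\rho+1<N-2n+\rho-1$, which is impossible as $\rho\le n$. So (1) holds.

\medskip
Given $X,Y$, take $\kappa(X,Y)$ disjoint paths from $X$ to $Y$, each with only its first vertex in $X$ and only its last in $Y$.
Since there are no more such paths, every vertex of $X\cap Y$ forms one of them. Take the arcs of these paths, and the pairs
$(u,u)$ where $u$ is not in $X\cup Y$ and is on none of the paths. These are permitted pairs, with distinct first terms in
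$V\setminus Y$ and distinct second terms in $V\setminus X$. The vertices of $V\setminus Y$ that are not first terms are the
$|X|-\kappa(X,Y)$ vertices of $X$ on none of the paths. So there are $n-|X|-|Y|+\kappa(X,Y)$ pairs, and \ref{explicit} follows
from (1).~\bbox

\begin{thm}\label{rich}
Given an invertible $c$-matrix $K$, we can find in deterministic polynomial time a rich integer $c$-matrix $K'$ with
$d(K')\ge d(K)$. Moreover, the number of digits of each entry of $K'$ is bounded by a fixed polynomial in $m$, independent
of $K$.
\end{thm}
\Proof
Let $d=d(K)$. Form a matrix with one row for each permitted pair $(a,b)$, listing the entries of $f_a\otimes g_b$, but computed
from the adjugate of $K$ in place of its inverse. This matrix has rank $d$. Choose a non-singular $d\times d$ submatrix, and let
$F$ be its determinant multiplied by $\det K$, regarded as a polynomial in the permitted entries of $K$. Then $F(K)\ne0$, and
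every $c$-matrix $K'$ with $F(K')\ne 0$ is invertible and satisfies $d(K')\ge d$. We can evaluate $F$ in polynomial time. It has
degree at most $2d+1\le 2m^2+1$ in each variable. So we can replace the permitted entries of $K$, one at a time, by members of
$\{0,\ldots,2m^2+1\}$, keeping $F$ non-zero. Let $K_0$ be the result.

Let $W$ be as in \ref{explicit}, and let $h\ge 1$ be the largest absolute value of an entry of $K_0$ or $W$. Consider the
following polynomials in $\tau$:
\begin{itemize}
\item $F(K_0+\tau W)$
\item each minor of $K_0+\tau W$ for which the corresponding minor of $W$ is non-zero.
\end{itemize}
They have integer coefficients. None of them is the zero polynomial, as we see from the constant term of the first and the
leading terms of the others. For any minor of $K_0+\tau W$, the absolute values of the coefficients sum to at most $(2mh)^m$.
For $F(K_0+\tau W)$ they therefore sum to at most $d!\,(2mh)^{2md+m}\le(2mh)^{5m^3}$. A non-zero integer root of an integer
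polynomial divides its lowest non-zero coefficient, and so $\tau=(2mh)^{5m^3}+1$ is a root of none of these polynomials.

Let $K'=K_0+\tau W$ for this $\tau$. Its entries have the required size, it is invertible, and $d(K')\ge d$. Also, every
submatrix of $K'$ has rank at least that of the corresponding submatrix of $W$. Let $X,Y\subseteq V$, and let
$\mu=n-|X|-|Y|+\kappa(X,Y)$; thus $\mu\le n$. By \ref{nullity} and \ref{explicit}, the inverse $M$ of $K'$ satisfies
\[
\rank M[X,Y]\ge\mu(N-2n)+N|X|+N|Y|-(N+1)n=N\kappa(X,Y)-2n\mu-n.
\]
Since $2n\mu+n\le 3n^2$, it follows that $K'$ is rich.~\bbox

\section{The main proof}

A non-terminal vertex $v$ is {\em essential} if there exist $A\subseteq S$ and $B\subseteq T$ such that $v$ belongs to every
minimum $(A,B)$-separator. These are the vertices at which the shrinking is obstructed, and most of the work is in the next
result. We denote the sets of in-neighbours and out-neighbours of $v$ by $\In(v)$ and $\Out(v)$.

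\begin{thm}\label{find}
Let $G$ be a digraph, let $S,T\subseteq V(G)$, and let $p=|S|$, $q=|T|$ and $r=\kappa(S,T)$. If $G$ has more than $r(p+q-r)$
non-terminal vertices, then one of them is not essential, and we can find such a vertex in deterministic polynomial time.
\end{thm}
\Proof
Let $V(G)=V=\{1,\ldots,n\}$, and put $\beta=r(p+q-r)$ and $J=15n^4$. Thus $\beta\le pq\le n^2$. The algorithm has $J$ rounds.
In round $j$ we put $N=4n^2+j$. At the start of this round $c(v)=N$ for every $v$, and during the round we take the vertices in
turn and raise each $c(v)$ to $N+1$. We maintain an invertible $c$-matrix $K$, which is initially the identity.

The step for a vertex $v$ is as follows. First we use \ref{rich} to make $K$ rich, without decreasing $d(K)$. Let $m=c(V)$, and
let $z=(v,N+1)$ be the new copy of $v$. We shall add a row and a column to $K$, both indexed by $z$, and we consider these
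{\em candidates}:
\begin{itemize}
\item the matrix in which the only non-zero new entry is a $1$ in position $(z,z)$
\item if $v$ is not a terminal, then for all $a_0\in\In(v)_c$, $b_0\in\Out(v)_c$ and $t\in\{1,\ldots,2m^2+2\}$, the matrix in
which the non-zero new entries are $1$ in position $(z,z)$, $-1$ in position $(a_0,z)$, and $-t$ in position $(z,b_0)$.
\end{itemize}
All these positions are permitted. We raise $c(v)$ to $N+1$, and replace $K$ by an invertible candidate with $d$ as large as
possible. The {\em gain} of the step is the total increase in $d(K)$.

There are $nJ$ steps, and $m=O(n^5)$ throughout. By \ref{rich}, the entries never have more than polynomially many digits. So
the algorithm runs in polynomial time.

\claim{1}{Every step has non-negative gain.}

\noindent
The first candidate is invertible. Its vectors $f_a,g_b$, for $a,b\ne z$, are those of $K$, with a zero coordinate appended if
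$z$ is a copy of a member of $S$ or $T$ respectively. So its value of $d$ is at least $d(K)$, and (1) follows.

\medskip
In (2) and (3) we examine the step for an essential vertex $v$ in round $j$. Here $K$ is the rich matrix to which the new row
and column are to be added, $M$ is its inverse, and $c,f_a,g_b$ all refer to $K$. For $a_0\in\In(v)_c$ and $b_0\in\Out(v)_c$,
let $\Pi(a_0,b_0)$ be the set of all pairs $(a,b)$ of members of $V_c$ such that
\begin{itemize}
\item $(a,b)$ is permitted, or
\item $a=a_0$ and $b\in\Out(v)_c$, or
\item $a\in\In(v)_c$ and $b=b_0$.
\end{itemize}

\claim{2}{There exist $a_0\in\In(v)_c$ and $b_0\in\Out(v)_c$ such that the tensors $f_a\otimes g_b$ with
$(a,b)\in\Pi(a_0,b_0)$ span a space of dimension at least $d(K)+2j-1$.}

\noindent
Choose $A\subseteq S$ and $B\subseteq T$ such that $v$ belongs to every minimum $(A,B)$-separator, and let $s=\kappa(A,B)$. We
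claim that
\[
\kappa(A,B\cup\In(v))\ge s+1\quad\mbox{and}\quad\kappa(A\cup\Out(v),B)\ge s+1.
\]
For let $X$ be an $(A,B\cup\In(v))$-separator. A path from $A$ to $B$ that avoids $v$ meets $X\setminus\{v\}$. A path from $A$
to $B$ that contains $v$ does not start at $v$, because $v$ is not a terminal; so the part of it before $v$ is a path from $A$
to $\In(v)$, and this too meets $X\setminus\{v\}$. Thus $X\setminus\{v\}$ is an $(A,B)$-separator not containing $v$, and so it
has at least $s+1$ members. The second inequality is symmetric.

Apply \ref{sep} to a minimum $(A,B)$-separator. We obtain subspaces $U,U'$, each of dimension at most $s(N+1)$. Let $\bar f_a$
be the image in $\mathbb{Q}^{A_c}/U$ of the restriction of $f_a$ to $A_c$, and define $\bar g_b\in\mathbb{Q}^{B_c}/U'$ in the
same way. Restricting and taking quotients gives a linear map
\[
\pi:\mathbb{Q}^{S_c}\otimes\mathbb{Q}^{T_c}\to(\mathbb{Q}^{A_c}/U)\otimes(\mathbb{Q}^{B_c}/U')
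\]
with $\pi(f_a\otimes g_b)=\bar f_a\otimes\bar g_b$. By the second bullet of \ref{sep}, $\pi$ vanishes on $\Theta(K)$.

Let $P$ be the span of the vectors $\bar f_a$ with $a\in\In(v)_c$, and let $Q$ be the span of the vectors $\bar g_b$ with
$b\in\Out(v)_c$. Since $U$ contains the columns of $M[A,B]$, and $K$ is rich,
\[
\dim P\ge\rank M[A,B\cup\In(v)]-\dim U\ge(s+1)N-3n^2-s(N+1)\ge N-4n^2=j.
\]
Similarly $\dim Q\ge j$. In particular we may choose $a_0\in\In(v)_c$ and $b_0\in\Out(v)_c$ with $\bar f_{a_0}\ne0$ and
$\bar g_{b_0}\ne0$. The space in (2) includes $\Theta(K)$, and its image under $\pi$ includes
\[
(\bar f_{a_0}\otimes Q)+(P\otimes\bar g_{b_0}),
\]
which has dimension $\dim P+\dim Q-1\ge 2j-1$. So (2) holds.

\claim{3}{The step has gain at least $2j-1$.}

\noindent
Let $a_0,b_0$ be as in (2). For rational $t$, let $K_t$ be the matrix described in the second kind of candidate. When $K_t$ is
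invertible, let $f^t_a,g^t_b$ be its vectors. The new copy $z$ is not a copy of a terminal. So column $z$ of the equation
$K_t^{-1}K_t=I$, and row $z$ of the equation $K_tK_t^{-1}=I$, give
\[
f^t_z=f^t_{a_0}\quad\mbox{and}\quad g^t_z=t\,g^t_{b_0}.
\]
Now $(z,b)$ is permitted for all $b\in\Out(v)_c$, and $(a,z)$ is permitted for all $a\in\In(v)_c$. Consequently, if $t\ne 0$ and
$K_t$ is invertible, then $\Theta(K_t)$ contains $f^t_a\otimes g^t_b$ for every $(a,b)\in\Pi(a_0,b_0)$.

On the other hand, $K_0$ is block triangular and invertible, and $f^0_a=f_a$ and $g^0_b=g_b$ for all $a,b\in V_c$. Form the
matrix whose rows list the entries of $f^t_a\otimes g^t_b$ for $(a,b)\in\Pi(a_0,b_0)$, computed from the adjugate of $K_t$ in
place of its inverse. Its entries are polynomials in $t$ of degree at most two, and it has at most $m^2$ columns. By (2), it has
a minor of order $d(K)+2j-1$ that is non-zero at $t=0$. The product of this minor with $\det K_t$ is a non-zero polynomial of
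degree at most $2m^2+1$, and so it is non-zero for some $t\in\{1,\ldots,2m^2+2\}$. For this $t$, the matrix $K_t$ is an
invertible candidate with $d(K_t)\ge d(K)+2j-1$. That establishes (3).

\claim{4}{At the end of the last round, $d(K)<(\beta+1)J^2$.}

\noindent
At that time every vertex has $N^*=4n^2+J+1$ copies. Apply \ref{sep} with $A=S$, $B=T$, and a separator of size $r$. Then
$\Theta(K)$ lies in the kernel of the quotient map onto $(\mathbb{Q}^{S_c}/U)\otimes(\mathbb{Q}^{T_c}/U')$, and the latter space
has dimension at least $(p-r)(q-r)(N^*)^2$. Hence $d(K)\le\beta(N^*)^2$. But $N^*\le J+5n^2=J(1+1/(3n^2))$, and so
$(N^*)^2\le J^2(1+7/(9n^2))$. Since $\beta\le n^2$, this gives (4).

\medskip
Suppose that in every round $j$, every non-terminal vertex has gain at least $2j-1$. There are at least $\beta+1$ such vertices,
so by (1) the total gain is at least
\[
(\beta+1)\sum_{j=1}^J(2j-1)=(\beta+1)J^2,
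\]
contrary to (4). Thus in some round $j$ the algorithm meets a non-terminal vertex whose gain is less than $2j-1$. By (3) that
vertex is not essential, and we output it. The proof of \ref{find} is complete.~\bbox

It remains to do the shrinking. Here is \ref{main} again.

\begin{thm}\label{main2}
There is a deterministic polynomial-time algorithm that, given a digraph $G$ and $S,T\subseteq V(G)$, finds a cover for $(S,T)$
with at most $r(p+q-r)$ non-terminal vertices, where $p=|S|$, $q=|T|$ and $r=\kappa(S,T)$.
\end{thm}
\Proof
We use induction on $|V(G)|$. If $G$ has at most $r(p+q-r)$ non-terminal vertices, we output $V(G)$. Otherwise, use \ref{find}
to find a non-terminal vertex $v$ that is not essential. Let $G'$ be obtained from $G\setminus v$ by adding an arc $uw$, where
it is not already present, for all distinct $u\in\In(v)$ and $w\in\Out(v)$.

Let $A\subseteq S$ and $B\subseteq T$. A path of $G$ from $A$ to $B$ becomes a path of $G'$ when $v$ is omitted. A path of $G'$
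becomes a walk of $G$ when $v$ is inserted in each new arc. So the $(A,B)$-separators in $G'$ are exactly the $(A,B)$-separators
in $G$ that do not contain $v$. As $v$ is not essential, one of these is a minimum separator in $G$. Hence $\kappa(A,B)$ is the
same in $G$ and $G'$, and every minimum $(A,B)$-separator in $G'$ is a minimum $(A,B)$-separator in $G$. In particular $r$ is
unchanged, and every cover in $G'$ is a cover in $G$. We apply the algorithm to $G'$. Altogether \ref{find} is used at most
$|V(G)|$ times, so the running time is polynomial.~\bbox

\section{Edge-cuts and odd cycles}

The two deductions in this section are standard. They follow~\cite{KW,KWoct,RSV}, with \ref{main} in place of the randomized
step.

\bigskip
\noindent{\bf Proof of \ref{edges}.}\ \
Let $S=T$ be the set of edges with an end in $X$, and apply \ref{main} to the line graph of $G$. We obtain a cover
$Z\subseteq E(G)$ with $|Z|\le k^2+k$. Contract every edge not in $Z$. None of the contracted edges has an end in $X$.

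Let $(X_1,X_2)$ be a partition of $X$, and let $A,B$ be the sets of edges with an end in $X_1,X_2$ respectively. A set of edges
meets every path of $G$ between $X_1$ and $X_2$ if and only if it is an $(A,B)$-separator in the line graph. So some minimum
edge-cut between $X_1$ and $X_2$ is a subset of $Z$, and it is still an edge-cut after the contractions. Since contraction
creates no new edge-cuts, \ref{edges} follows.~\bbox

For \ref{oct} we use two known deterministic algorithms for $n$-vertex graphs. The algorithm of Reed, Smith and
Vetta~\cite{RSV} decides in time $4^kn^{O(1)}$ whether there is an odd cycle transversal of size at most $k$. The algorithm of
Garg, Vazirani and Yannakakis~\cite{GVY} finds in polynomial time an odd cycle transversal whose size is within a factor
$O(\log n)$ of the minimum.

\bigskip
\noindent{\bf Proof of \ref{oct}.}\ \
Let $G$ have $n$ vertices. If $n\ge 2^k$, the first algorithm decides the question in polynomial time. Otherwise the second
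algorithm either shows that the answer is no, or finds an odd cycle transversal $X$ with $|X|=O(k\log n)=O(k^2)$. Let
$(V_0,V_1)$ be a bipartition of $G\setminus X$. Form $H$ from $G\setminus X$ by adding two terminals $x^0,x^1$ for each
$x\in X$, where $x^i$ is adjacent to the neighbours of $x$ in $V_i$. Apply \ref{main} to $H$, with $S=T$ the set of these
terminals, and let $Z$ be the resulting cover. Let $Z'=X\cup(Z\setminus S)$. Then $|Z'|\le|X|+4|X|^2=O(k^4)$.

\claim{1}{Some minimum odd cycle transversal of $G$ is a subset of $Z'$.}

\noindent
Let $Y$ be a minimum odd cycle transversal, and let $\chi$ be a proper colouring of $G\setminus Y$ with the integers modulo two.
Give $u\in V_i\setminus Y$ the label $\chi(u)+i$, and for $x\in X\setminus Y$ give $x^i$ the label $\chi(x)+i+1$. Adjacent
labelled vertices of $H$ have the same label. Let $A,B$ be the sets of terminals with labels $0,1$ respectively, and let $D$ be
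the set of unlabelled terminals. Then $Y\setminus X$ is an $(A,B)$-separator in $H\setminus D$. So there is an
$(A,B)$-separator $C\subseteq Z$ in $H\setminus D$ with $|C|\le|Y\setminus X|$.

Let $Y'$ consist of $Y\cap X$, the non-terminal vertices in $C$, and all $x\in X$ such that $x^0$ or $x^1$ is in $C$. Then
$Y'\subseteq Z'$ and $|Y'|\le|Y|$. Colour $X\setminus Y'$ by $\chi$. For each component of $G\setminus(X\cup Y')$, the terminals
$x^i$ with $x\notin Y'$ that have a neighbour in it all have the same label, say $\ell$; if there are none, take $\ell=0$. Give
the vertices of this component in $V_i$ the colour $\ell+i$. This is a proper colouring of $G\setminus Y'$, so (1) holds.

\medskip
A {\em link} is a path of $G$ with distinct ends in $Z'$ and no other vertex in $Z'$, or a cycle of $G$ with exactly one vertex
in $Z'$. Form $G'$ from the vertex set $Z'$ as follows:
\begin{itemize}
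\item if distinct $u,v\in Z'$ are joined by a link of odd length, add the edge $uv$
\item if distinct $u,v\in Z'$ are joined by a link of even length, add $k+1$ paths of length two between them, with new middle
vertices
\item if $u\in Z'$ is on a link that is an odd cycle, add $k+1$ triangles, each consisting of $u$ and two new vertices.
\end{itemize}
Since $G\setminus Z'$ is bipartite, these conditions can be tested in polynomial time. The graph $G'$ has $O(k^9)$ vertices.

Let $Y\subseteq Z'$. Every odd cycle of $G$ meets $Z'$, and so is a union of links. Hence an odd cycle of $G\setminus Y$ yields
a closed walk of odd length in $G'\setminus Y$, and an odd cycle of $G'\setminus Y$ yields one in $G\setminus Y$. So $Y$ is an
odd cycle transversal of $G$ if and only if it is one of $G'$. By (1), if $G$ has a transversal of size at most $k$ then so
does $G'$. Conversely, let $Y$ be a transversal of $G'$ with $|Y|\le k$. In each set of $k+1$ added paths or triangles there is
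one whose new vertices are not in $Y$. So $Y\cap Z'$ is also a transversal of $G'$, and hence of $G$. The proof of \ref{oct} is
complete.~\bbox

\end{document}
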